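\documentclass[10pt, a4paper, reqno]{amsart}
\usepackage{amssymb, mathrsfs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{prop}{section}
\numberwithin{equation}{section}

\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\FF{\mathbb{F}}
\newcommand\Ad{\mathbf{A}}
\newcommand\Ga{\mathbb{G}_{\mathrm a}}
\newcommand\Gm{\mathbb{G}_{\mathrm m}}
\newcommand\Os{\mathcal{O}}
\newcommand\N{\mathfrak{N}}
\newcommand\pfr{\mathfrak{p}}
\newcommand\qfr{\mathfrak{q}}
\newcommand\dfr{\mathfrak{d}}
\newcommand\nfr{\mathfrak{n}}
\newcommand\dd{\,\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}

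\begin{document}

\title[Toroidal families of additive varieties]
{Points of bounded height on toroidal families of additive varieties over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{1}

\begin{abstract}
  We establish the Manin--Peyre asymptotic formula, outside an explicit thin set, for split toroidal families of equivariant compactifications of vector groups over toric varieties. The number field, the dimension, the anticanonical height and the multiplicities in the degenerate fibres are arbitrary, and the torus is not assumed to act. We replace points by adelic volumes in the fibres and then average over the base, controlling the resulting power residue symbols by sieve methods.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Chambert-Loir and Tschinkel \cite{CLT02} proved Manin's conjecture \cite{FMT89} for equivariant compactifications of $\Ga^n$ over a number field $K$, after Batyrev and Tschinkel \cite{BT98} had settled the case of tori. In this article, we consider compactifications $X$ of $\Ga^n\times\Gm^r$ on which only the first factor is required to act. If the orbits degenerate toroidally, we show that the number of rational points of anticanonical height at most $B$ outside a thin set is
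\begin{equation*}
  c_{X,H}B(\log B)^{\rho-1}(1+o(1)),
\end{equation*}
where $\rho$ is the Picard rank and $c_{X,H}$ is the constant of Peyre \cite{Pey95}.

Earlier results based on group actions use a dense orbit. Shalika and Tschinkel \cite{ST16} treated bi-equivariant compactifications of unipotent groups, Tanimoto and Tschinkel \cite{TT12} treated certain compactifications of $\Ga\rtimes\Gm$, and the recent preprint \cite{Pre26} deals with algebraic groups and homogeneous spaces. Individual singular del Pezzo surfaces with a $\Ga$-action have been studied over $\QQ$ by means of universal torsors, for example in \cite{BBD07,BB13,BD15}. There the counting problem leads to quadratic or cubic congruences. In our setting, congruences of every degree occur, and the moduli of some appear as coefficients of others.

Our result does not reach the central open cases of the conjecture, the smooth del Pezzo surfaces of low degree. These carry no vector fields, and neither does the quintic surface treated by Bernert and Derenthal \cite{BD25}. From their work we take the plan of first confining the variables to their typical ranges by an upper bound, so that the asymptotic analysis is only needed there.

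\subsection{The varieties and their height functions}\label{sec:setup}

Let $G=\Ga^n$ and $T=\Gm^r$ with $n+r\ge1$, and let $U=G\times T$ have coordinates $(y,t)$. Let $X$ be a smooth projective variety over $K$ that contains $U$ as a dense open subset. We assume the following.
\begin{enumerate}
  \item[(A)] The action of $G$ on $U$ by translations extends to $X$.
  \item[(B)] The boundary $D=X\setminus U$ is a strict normal crossings divisor whose components $D_j$, $j\in J$, are geometrically irreducible.
  \item[(C)] The projection $U\to T$ extends to a flat morphism $\pi:X\to Y$ to a smooth projective toric variety, and the forms $\mathrm dt_1/t_1,\dots,\mathrm dt_r/t_r$ are linearly independent in every fibre of $\Omega^1_X(\log D)$.
\end{enumerate}
The second part of (C) says that $\pi$ is toroidal. For $r=1$, it only requires $X$ and the strata of $D$ to be smooth over $\Gm\subset\PP^1$.

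Let $\omega=\mathrm dy_1\wedge\dots\wedge\mathrm dy_n\wedge \mathrm dt_1/t_1\wedge\dots\wedge\mathrm dt_r/t_r$. Fix any continuous adelic metric on the canonical bundle of $X$, and put $H_v=\|\omega\|_v$ on $U(K_v)$. Then $H=\prod_vH_v$ is the associated anticanonical height on $U(K)$.

\begin{remark*}
  The extreme cases $n=0$ and $r=0$ belong to \cite{BT98} and \cite{CLT02}. For $r=1$, the degenerate fibres can be prescribed almost freely. Blow up two copies of $\PP^n\times\mathbb A^1$ along arbitrary subschemes supported over the origin, such that the results are smooth and have boundary as in (B). Give the two copies the coordinates $(t^Ny,t)$ and $(t^{-N}y,t^{-1})$, and glue. For large $N$, translations in $y$ preserve both subschemes, so (A)--(C) hold.

  Moreover, every split rational ruled surface $X\to\PP^1$ with singular fibres at most over $0,\infty$ and with a nontrivial fibrewise $\Ga$-action is covered. Indeed, over $\Gm$ the action is generated by $f(t)\partial_y$ for a suitable coordinate $y$ and some $f\in K[t]$ with $f(0)\ne0$. Since $1/f$ is regular at $0$ and $\infty$, the field $\partial_y$ also generates an action on $X$.
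\end{remark*}

\subsection{The main result}

\begin{theorem*}
  Let $X$ satisfy \textup{(A)--(C)}. There are an integer $M\ge1$ and a finite set $S_0$ of places with the following property. The set
  \begin{equation*}
    Z=\{t\in T(K):\text{the vectors $v_\pfr(t)$, $\pfr\notin S_0$, do not generate $(\ZZ/M\ZZ)^r$}\}
  \end{equation*}
  is thin, and for every height $H$ as above, we have
  \begin{equation*}
    |\{(y,t)\in U(K): t\notin Z,\ H(y,t)\le B\}|=c_{X,H}B(\log B)^{\rho-1}(1+o(1))
  \end{equation*}
  as $B\to\infty$. Here $\rho=|J|-r$ is the Picard rank, and
  \begin{equation*}
    c_{X,H}=\alpha(X)\lambda_K^{\rho}\prod_{v\mid\infty}\tau_v\prod_\pfr\left(1-\frac1{\N\pfr}\right)^{\rho}\tau_\pfr,
    \qquad \tau_v=\int_{U(K_v)}\frac{|\omega|_v}{H_v},
  \end{equation*}
  is Peyre's constant, with $\lambda_K$ the residue of $\zeta_K$ at $1$ and $\alpha(X)$ as in Lemma~\ref{lem:alpha}.
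\end{theorem*}

This is the thin set form of the conjecture \cite{Pey03,LST22}, which was prompted by the counterexample in \cite{BT96}. Even for surfaces, the formula can fail by an arbitrarily large power of $\log B$ if $Z$ is not removed; see the remark at the end of the article.

\subsection{Overview of the proof}

Because of (A), the height changes little under small adelic translations. Hence we may compare the number of points with the sum over $t$ of the volumes of adelic height balls in the fibres, in the spirit of \cite{DRS93,EM93,GMO08}. We average over $t$ before testing equidistribution against a character of $G$. As a result, no estimate has to be uniform in the character, and no individual fibre has to be counted.

The volumes are parameterized by one ideal $\eta_j$ for each boundary component, as in \cite{CLT10}. Without a torus action, they depend on more than the valuations of $t$: a prime can divide $\eta_j$ only if $t$ lifts locally to a certain Kummer cover of $T$. Expanding these conditions into characters gives the expected main term, provided that all $\eta_j$ are large.

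The difficulty lies in the range where some $\eta_j$ is small. Ignoring the Kummer conditions there loses a large power of $\log B$, and for $t\in Z$ this loss is real. Proposition~\ref{prop:upper} shows that outside $Z$ the loss is at most $(\log B)^{1/4}$, which suffices. We prove it by summing over the variables in decreasing order of size, using the method of Erd\H os \cite{Erd52} and Shiu \cite{Shi80}. Each summation replaces the remaining Kummer covers by quotients, so the shape of the sum is preserved. The few characters without cancellation are removed by Linnik's large sieve argument \cite{Lin42}.

\subsection{Plan of the article}

Section~\ref{sec:conjecture} identifies the leading constant. Section~\ref{sec:parameterization} computes the local volumes and turns the counting problem into a sum over ideals. Section~\ref{sec:restrictions} contains the sieve estimates, and Section~\ref{sec:main} the evaluation of the sum.

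\subsection{Notation and conventions}

Let $\Ad$ be the adele ring of $K$ and $\psi=\prod_v\psi_v$ the standard character of $\Ad/K$. We use normalized absolute values and self-dual measures on the $K_v$, and we write $\mathrm d^\times t$ for the measure $\prod_i|\mathrm dt_i/t_i|$. The norm of a prime $\pfr$ is $\N\pfr$, and its residue field is $\FF_\pfr$.

For $m\in\ZZ^r$, a scalar $x$ and $t\in T$, we put $x^m=(x^{m_1},\dots,x^{m_r})\in T$ and $t^m=\prod_it_i^{m_i}$. For a subgroup $\Lambda\subset\ZZ^r$ of finite index, let $\iota:T_\Lambda=\Lambda\otimes\Gm\to T$ be the natural isogeny. From now on, $m_j\in\ZZ^r$ denotes the vector of orders of $t_1,\dots,t_r$ along $D_j$, and $\operatorname{div}\omega=-\sum_j\kappa_jD_j$. For $e\in\ZZ_{\ge0}^J$, let $|e|=\sum_je_j$ and $\kappa\cdot e=\sum_j\kappa_je_j$.

We assume that $B$ is large and put $L=\log B$. A quantity is \emph{negligible} if it is $O(L^{-A})$ for every $A$. Implied constants may depend on $X$, the metric, the test functions and the set $S$ of places introduced below. Those in estimates for a single prime, and those in terms $O(P^{-1/2})$ and $O(\theta)$, are independent of $S$.

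\section{The Manin--Peyre conjecture}\label{sec:conjecture}

\begin{lemma}\label{lem:boundary}
  We have $\kappa_j\ge1$ for all $j$. If $m_j=0$, then $\pi(D_j)=Y$. Otherwise $\pi(D_j)$ is the toric divisor whose ray contains $m_j$. Each primitive ray generator of the fan of $Y$ equals $m_j$ for some $j$ such that $D_j\to\pi(D_j)$ has geometrically irreducible generic fibre.
\end{lemma}

\begin{proof}
  By (A), the fields $\partial_{y_i}$ are regular and tangent to $D$. By (C), they are sections of the rank $n$ subbundle of $T_X(-\log D)$ annihilated by the $\mathrm dt_i/t_i$. Their exterior product has order $\kappa_j-1$ along $D_j$, so $\kappa_j\ge1$.

  If $m_j=0$, the $\mathrm dt_i/t_i$ restrict to independent forms on $D_j$, which therefore dominates $Y$. If $m_j\ne0$, then $\pi(D_j)$ lies in $Y\setminus T$ and is a divisor by flatness.

  The section $y=0$ extends to the generic point of any toric divisor $E$, and the pullback of $\pi^*E$ along it is $E$. Hence it meets a component $D_j$ that has multiplicity one in $\pi^*E$. The generic fibre of $D_j\to E$ is smooth and connected and has a rational point, so it is geometrically irreducible.
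\end{proof}

In particular, the $m_j$ generate $\ZZ^r$. Define
\begin{equation*}
  \ell:\RR^J\to\RR^{r+1},\qquad \ell(\xi)=\Big(\sum_j\xi_jm_j,\ \sum_j\kappa_j\xi_j\Big).
\end{equation*}

\begin{lemma}\label{lem:alpha}
  The Picard rank of $X$ is $|J|-r$, and $\ell$ is surjective. The polytope $\RR_{\ge0}^J\cap\ell^{-1}(0,1)$ contains a point with positive coordinates. Its volume, for the quotient of the Lebesgue measures on $\RR^J$ and $\RR^{r+1}$, is Peyre's invariant $\alpha(X)$.
\end{lemma}

\begin{proof}
  Since $\Pic U=0$ and the units on $U$ are constant multiples of monomials in $t$, there is an exact sequence $0\to\ZZ^r\to\ZZ^J\to\Pic X\to0$, over $K$ and over $\overline K$.

  By Borel's fixed point theorem, each nonempty complete linear system contains a $G$-invariant divisor. An invariant prime divisor outside $D$ is the closure of $G\times V$ for a divisor $V\subset T$. By Lemma~\ref{lem:boundary}, this closure is $\pi^*\overline V$, and $\overline V$ is linearly equivalent to an effective toric divisor. Thus the $D_j$ generate the effective cone, whose dual is $\{\xi\in\RR_{\ge0}^J:\sum_j\xi_jm_j=0\}$. Since $\ZZ^J\to\ZZ^r$ is onto, our measure is normalized as in \cite{Pey95}. The class of a complete intersection of very ample divisors gives a positive point, and with it the surjectivity of $\ell$.
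\end{proof}

As $X$ is rational, its Brauer group is constant and it satisfies weak approximation. The Galois action on its geometric Picard group is trivial. Hence Peyre's constant is $\alpha(X)$ times the Tamagawa volume of $X(\Ad)$, which is the number $c_{X,H}$ in the Theorem. The Euler product converges because
\begin{equation}\label{eq:tau}
  \tau_\pfr=\frac{|X(\FF_\pfr)|}{\N\pfr^{n+r}}=1+\frac{\rho}{\N\pfr}+O(\N\pfr^{-3/2})
\end{equation}
for almost all $\pfr$, by the Lang--Weil estimate for the $D_j$.

\section{Parameterization}\label{sec:parameterization}

\subsection{Kummer covers attached to the boundary}

For $I\subset J$, let $D_I^\circ$ be the set of points that lie on $D_j$ exactly for $j\in I$. Let $N_I\to D_I^\circ$ be the product of the punctured normal bundles of these $D_j$. In terms of local equations $z_j$, we can write $t=u\prod_{j\in I}z_j^{m_j}$ with a regular $T$-valued function $u$. Using the fibre coordinates $w_j=\mathrm dz_j$, we define the leading coefficient map
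\begin{equation*}
  \phi_I:N_I\to T,\qquad (x,w)\mapsto u(x)\prod_{j\in I}w_j^{m_j}.
\end{equation*}
It does not depend on the $z_j$. The cotangent bundle of $N_I$ is the pullback of $\Omega^1_X(\log D)$, so (C) shows that $\phi_I$ is smooth of relative dimension $n$.

\begin{lemma}\label{lem:kummer}
  For each $j$, there are a subgroup $\Lambda_j\subset\ZZ^r$ of finite index containing $m_j$ and a point $c_j\in T(K)$ such that $\phi_j$ factors as
  \begin{equation*}
    N_j\longrightarrow T_{\Lambda_j}\xrightarrow{\ c_j\iota\ }T,
  \end{equation*}
  where the first map is smooth with geometrically irreducible fibres. The vectors $m_j$ with $\Lambda_j=\ZZ^r$ generate $\ZZ^r$.
\end{lemma}

\begin{proof}
  Let $O$ be the dense torus orbit in $\pi(D_j)$. Over $O$, the map $D_j\to\pi(D_j)$ is proper, and by (C) it is smooth on every stratum. By Ehresmann's theorem, $D_j^\circ(\CC)\to O(\CC)$ is a locally trivial fibration.

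  The same holds for $\phi_j$. This is clear if $m_j=0$. Otherwise, choose coordinates with $m_j=(\mu,0,\dots,0)$, so that $T=\Gm\times O$. Then $\phi_j^{-1}(\{1\}\times O)$ is a finite \'etale cover of $D_j^\circ$, and scaling $w_j$ gives local triviality in the first coordinate.

  Consequently, the components of the fibres of $\phi_j$ form a finite covering of $T(\CC)$. Therefore the normalization of $T$ in the function field of $N_j$ is \'etale over $T$, and $N_j$ has geometrically irreducible fibres over it. This cover is geometrically connected by (B), so it is a twist of some $T_{\Lambda_j}\to T$. By Hilbert's Theorem~90, the twist is given by a translation $c_j$. The orbits of the scaling action lift the cocharacter $m_j$, so $m_j\in\Lambda_j$. The last claim follows from Lemma~\ref{lem:boundary}.
\end{proof}

We call $j$ \emph{simple} if $\Lambda_j=\ZZ^r$. Choose $M$ with $M\ZZ^r\subset\Lambda_j$ for all $j$. Let $S_0$ consist of the archimedean places, the primes dividing $M$ and the primes where some $c_j$ is not a unit. This defines $Z$.

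If $t\in Z$, there are a prime number $l\mid M$ and a nonzero $a\in\{0,\dots,l-1\}^r$ such that
\begin{equation}\label{eq:thin}
  l\mid v_\pfr(t^a)\quad\text{for all }\pfr\notin S_0.
\end{equation}
This leaves finitely many possibilities for $t^a$ modulo $l$-th powers, so $Z$ is thin.

For $\Lambda\supset M\ZZ^r$, $\pfr\notin S_0$ and $\gamma\in T(K_\pfr)$ with $v_\pfr(\gamma)\in\Lambda$, let $R_\Lambda(\gamma;\pfr)\le M^r$ be the number of preimages of $\gamma$ in $T_\Lambda(K_\pfr)$. By Hensel's lemma, $\gamma$ has a well-defined class in $T(\FF_\pfr)/\iota(T_\Lambda(\FF_\pfr))$, and
\begin{equation}\label{eq:characters}
  R_\Lambda(\gamma;\pfr)=\sum_{\chi_\pfr}\chi_\pfr(\gamma),
\end{equation}
where $\chi_\pfr$ runs through the characters of this quotient. For $m\in\ZZ^r$, it follows that
\begin{equation}\label{eq:average}
  \frac1{\N\pfr-1}\sum_{x\in\FF_\pfr^\times}R_\Lambda(\gamma x^m;\pfr)=R_{\Lambda+\ZZ m}(\gamma;\pfr),
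  \qquad R_\Lambda(\gamma;\pfr)\le M^rR_{\Lambda+\ZZ m}(\gamma;\pfr).
\end{equation}

We also need the dependence on $\pfr$. Write $\vartheta\in\Hom(\ZZ^r/\Lambda,\QQ/\ZZ)$ as $a/g$, where $g$ is its order and $a\in\ZZ^r$. Let $K_g=K(\zeta_g)$. For $\gamma\in T(K)$, let $\chi_{\gamma,\vartheta}$ be the primitive Hecke character of $K_g$ given by the $g$-th power residue symbol of $\gamma^a$. It depends only on $\gamma$ modulo $\iota(T_\Lambda(K))$. It ramifies above $\pfr\notin S_0$ exactly when $\vartheta(v_\pfr(\gamma))\ne0$. The prime $\pfr$ splits completely in $K_g$ if and only if $g\mid\N\pfr-1$. Grouping the terms of \eqref{eq:characters} by the cyclic groups they generate, we therefore obtain
\begin{equation}\label{eq:frobenian}
  R_\Lambda(\gamma;\pfr)=1+\sum_{\vartheta\ne0}\frac1{[K_g:K]}\sum_{\substack{\mathfrak P\mid\pfr\\ \N\mathfrak P=\N\pfr}}\chi_{\gamma,\vartheta}(\mathfrak P)
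  \qquad\text{if }v_\pfr(\gamma)=0.
\end{equation}

\subsection{Local volumes}

Let $S\supset S_0$ be a finite set of places containing the primes ramified over $\QQ$, such that $\Os_S$ is a principal ideal domain. We also require that (A)--(C) and Lemma~\ref{lem:kummer} spread out to a model over $\Os_S$ that induces the metric outside $S$. Let $P$ be the least norm of a prime outside $S$. At the very end, we will let $P\to\infty$.

Put $q_\pfr=\N\pfr$, and $q_v=2$ for $v\mid\infty$. Fix metrics on the $\Os(D_j)$, given by the model outside $S$, for which the canonical sections $s_j$ have norm at most $1$. For $x\in U(K_v)$, let $e_v(x)\in\ZZ_{\ge0}^J$ have coordinates $\lfloor-\log_{q_v}\|s_j(x)\|_v\rfloor$. Where $e_v=e$, we have
\begin{equation}\label{eq:sizes}
  H_v\asymp q_v^{\kappa\cdot e},\qquad(\log_{q_v}|t_i|_v)_i=-\sum_je_jm_j+O(1),
\end{equation}
and both relations are equalities without error for $v\notin S$. We define
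\begin{equation*}
  \delta_v(e,t)=q_v^{|e|-\kappa\cdot e}\vol\{y\in G(K_v):e_v(y,t)=e\}.
\end{equation*}

\begin{lemma}\label{lem:local}
  We have $\delta_v(e,t)\ll1$, uniformly in $e$ and $t$, and uniformly in $v\notin S$. Let $\pfr\notin S$ and $v_\pfr(t)=\sum_je_jm_j$. Then $\delta_\pfr(e,t)=1$ if $e=0$, and
  \begin{equation*}
    \delta_\pfr(e,t)=R_{\Lambda_j}(t/c_j;\pfr)\big(1+O(\N\pfr^{-1/2})\big)
  \end{equation*}
  if $e$ has support $\{j\}$.
\end{lemma}

\begin{proof}
  Locally, $\omega$ is $\prod_jz_j^{1-\kappa_j}$ times a generator of the logarithmic canonical bundle. So we have to estimate volumes with respect to the quotient of such a generator by $\mathrm d^\times t$.

  For $v\in S$, cover $X(K_v)$ by finitely many compact sets with \'etale coordinates adapted to $D$. The forms $\mathrm dz/z$ for the boundary coordinates and $\mathrm dz$ for the others are a basis of $\Omega^1_X(\log D)$. By (C), we may assume that one $r\times r$ minor of the $\mathrm dt_i/t_i$ in this basis is bounded away from zero. The projection of a fibre of $t$ to the remaining $n$ coordinates is then \'etale, with boundedly many sheets by B\'ezout's theorem. Its image has bounded volume, because each $|z_j|_v$ is fixed up to a bounded factor.

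  For $\pfr\notin S$, let $\varpi$ be a uniformizer and $I$ the support of $e$. Reducing $x$ and the $z_j(x)\varpi^{-e_j}$ modulo $\pfr$ partitions the set $\{e_\pfr=e\}$ into polydiscs indexed by $N_I(\FF_\pfr)$. On each of them, $t\varpi^{-v_\pfr(t)}$ and its Jacobian reduce to those of $\phi_I$. By Hensel's lemma, $\delta_\pfr(e,t)$ is $\N\pfr^{-n}$ times the number of $\FF_\pfr$-points in the fibre of $\phi_I$ over $t\varpi^{-v_\pfr(t)}$. Now apply Lemma~\ref{lem:kummer} and the Lang--Weil estimate.
\end{proof}

\begin{lemma}\label{lem:oscillation}
  Let $b\in K^n\setminus\{0\}$. For almost all $\pfr$, we have
  \begin{equation*}
    \sum_e\N\pfr^{-\kappa\cdot e}\int_{T(K_\pfr)}\left|\int_{e_\pfr(y,t)=e}\psi_\pfr(b\cdot y)\dd y\right|\mathrm d^\times t\le\left(1-\frac1{2\N\pfr}\right)\tau_\pfr.
  \end{equation*}
\end{lemma}

\begin{proof}
  The function $b\cdot y$ is nonconstant on the generic fibre of $\pi$. So it has a pole, of order $d\ge1$ say, along some $D_j$ with $m_j=0$. Without the character, the left-hand side is $\tau_\pfr$, and the $j$-th unit vector $e$ contributes $(1+o(1))\N\pfr^{-1}$. It suffices to show that, with the character, this $e$ contributes $O(\N\pfr^{-2})$.

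  Write $b\cdot y=z_j^{-d}f$ locally, and use the polydiscs from the previous proof. Those on which $f\equiv0\pmod\pfr$ form a proportion $O(\N\pfr^{-1})$. At the others, the map $(\phi_j,w_j^{-d}f)$ is smooth if $\pfr\nmid d$, because $\phi_j$ is independent of $w_j$. For $d\ge2$, the integral over each fibre of $t$ in such a polydisc therefore vanishes. For $d=1$, the character is constant on the polydisc, and its values for the $\N\pfr-1$ choices of $w_j$ add up to $-1$.
\end{proof}

\subsection{From points to volumes}

For a nonnegative $w\in C_c(\RR_{>0})$ and $b\in K^n$, let
\begin{equation*}
  V_b(w,B)=\sum_{t\in T(K)\setminus Z}\int_{G(\Ad)}w\left(\frac{H(y,t)}B\right)\psi(b\cdot y)\dd y.
\end{equation*}

\begin{prop}\label{prop:reduction}
  The Theorem holds if, for all fixed $w$ and $b$,
  \begin{equation}\label{eq:goal}
    \lim_{B\to\infty}\frac{V_b(w,B)}{BL^{\rho-1}}=
    \begin{cases}c_{X,H}\int_0^\infty w(x)\dd x,&b=0,\\0,&b\ne0.\end{cases}
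  \end{equation}
\end{prop}

\begin{proof}
  Let $\epsilon>0$. For $\pfr\notin S$, the function $H_\pfr$ is invariant under $G(\Os_\pfr)$. By (A) and the compactness of $X(K_v)$ for $v\in S$, there is a neighbourhood of $0$ in $G(\Ad)$ whose translations change $\log H$ by at most $\epsilon$. Let $\varphi\ge0$ be a Schwartz--Bruhat function of integral $1$ supported there. Choose nonnegative $w_\pm\in C_c(\RR_{>0})$ with $w_-(x')\le w(x)\le w_+(x')$ whenever $|\log(x/x')|\le\epsilon$. Then $\sum_{y,\,t\notin Z}w(H(y,t)/B)$ lies between the two numbers
  \begin{equation*}
    \sum_{t\notin Z}\int_{G(\Ad)}w_\pm\left(\frac{H(y,t)}B\right)\sum_{y'\in G(K)}\varphi(y-y')\dd y=\sum_{b\in K^n}\widehat\varphi(b)V_b(w_\pm,B),
  \end{equation*}
  where we used Poisson summation. Since $\sum_b|\widehat\varphi(b)|<\infty$ and $|V_b|\le V_0$, we may apply \eqref{eq:goal} termwise. Letting $\epsilon\to0$ gives the Theorem with the weight $w$. As $H\gg1$ on $U(K)$, a dyadic decomposition removes the weight.
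\end{proof}

Let $\eta=(\eta_j)_{j\in J}$ run through tuples of nonzero ideals of $\Os_S$. We say that $t\in T(K)$ \emph{belongs to} $\eta$ if $v_\pfr(t)=\sum_jv_\pfr(\eta_j)m_j$ for all $\pfr\notin S$. These $t$ form a coset of $T(\Os_S)$. For them, put $\delta(\eta,t)=\prod_{\pfr\notin S}\delta_\pfr(v_\pfr(\eta),t)$. With $K_S=\prod_{v\in S}K_v$ and a function $\Phi$ on $T(K_S)\times\RR_{>0}$, let
\begin{equation*}
  \Sigma(\Phi)=\sum_\eta\frac1{\prod_j\N\eta_j}\sum_{\substack{t\text{ belongs to }\eta\\t\notin Z}}\delta(\eta,t)\,\Phi\Big(t,\frac{\prod_j\N\eta_j^{\kappa_j}}B\Big).
\end{equation*}
Splitting $G(\Ad)$ according to the $e_\pfr$ with $\pfr\notin S$ yields
\begin{equation}\label{eq:V}
  V_0(w,B)=B\,\Sigma(\Phi_0),\qquad|V_b(w,B)|\le B\,\Sigma(|\Phi_b|),
\end{equation}
where
\begin{equation}\label{eq:Phi}
  \Phi_b(t,x)=x\int_{G(K_S)}w\Big(x\prod_{v\in S}H_v(y,t)\Big)\prod_{v\in S}\psi_v(b\cdot y)\dd y.
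\end{equation}

We bound $\delta$ by simpler functions. Let $C_0$ be a large constant independent of $S$, and assume $P>4C_0^2$. Let $h^\pm(\eta)$ be the product over all $\pfr\mid\prod_j\eta_j$ of the following factors. If $\pfr$ divides only one $\eta_j$, the factor is $1\pm C_0\N\pfr^{-1/2}$. Otherwise, it is $C_0$ for $h^+$ and $0$ for $h^-$. By Lemma~\ref{lem:local}, $\delta$ lies between the nonnegative functions
\begin{equation}\label{eq:deltapm}
  \delta^\pm(\eta,t)=h^\pm(\eta)\prod_j\prod_{\substack{\pfr\mid\eta_j\\ \pfr\nmid\eta_i\text{ for }i\ne j}}R_{\Lambda_j}(t/c_j;\pfr).
\end{equation}
These functions and the set $Z$ are invariant under the group $\Gamma=T(\Os_S)^M$ of $M$-th powers, which has finite index in $T(\Os_S)$.

\section{Restrictions of the counting problem}\label{sec:restrictions}

In this section, $N_j\ge1$ are numbers with $\log N_j\ll L$. Let $\nu(\eta)$ be the number of primes dividing $\prod_j\eta_j$. We have $\delta^+\le C^{\nu(\eta)}$ for a constant $C$. For fixed $C$ and squarefree $\qfr$, distributing the primes of $\qfr$ among the $\eta_j$ gives the trivial bound
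\begin{equation}\label{eq:trivial}
  \sum_{\substack{\N\eta_j\le N_j\\ \qfr\mid\prod_j\eta_j}}C^{\nu(\eta)}\ll\frac{L^{O(1)}}{\N\qfr^{1/2}}\prod_jN_j.
\end{equation}

\subsection{Removing exceptional characters}\label{sec:exceptional}

We consider primitive unitary Hecke characters $\chi$ of the fields $K_g$ with $g\mid M$, including $K_1=K$. We require that they are trivial on the diagonal $\RR_{>0}$, that they are at most tamely ramified outside $S$, and that their components above $S$ lie in a fixed finite set. This set is chosen so that all $\chi_{\gamma,\vartheta}$ are included.

Let $Q(\chi)$ be twice the norm of the part of the conductor prime to $S$, and let $\qfr_\chi$ be the product of the primes of $K$ below that part. Then $Q(\chi)\le2\N\qfr_\chi^M$, and there are $O(Q^2)$ characters with $Q(\chi)\le Q$. Only characters with $Q(\chi)\le\exp(L^2)$ will occur, and we restrict to these.

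We use a standard consequence of the convexity bound (see \cite[Chapter~5]{IK04}). There is $\sigma_0>0$ such that
\begin{equation}\label{eq:convexity}
  \sum_{\N\nfr\le x}\chi(\nfr)=x\operatorname*{Res}_{s=1}L(s,\chi)+O(Qx^{1-\sigma_0})
\end{equation}
for all Hecke characters of these fields that are trivial on $\RR_{>0}$, have infinity type in a fixed finite set and have a modulus of norm $O(Q)$. They need not be primitive.

Put $C_1=4/\sigma_0$ and $\sigma=1/(28MC_1)$. Let $0<\theta<1/4$ be a small constant, to be fixed in Proposition~\ref{prop:upper}, and let $y_0=\exp(L^\theta)$. We call a nontrivial $\chi$ \emph{exceptional} if
\begin{equation*}
  \Big|\sum_{\N\pfr\le y}\chi(\pfr)\Big|>y^{1-\sigma}\quad\text{for some }y\in[y_0,Q(\chi)^{C_1}].
\end{equation*}
We call $\eta$ exceptional if $\qfr_\chi\mid\prod_j\eta_j$ for some exceptional $\chi$.

\begin{lemma}\label{lem:exceptional}
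  For fixed $C$, the sum of $C^{\nu(\eta)}/\prod_jN_j$ over the exceptional $\eta$ with $\N\eta_j\le N_j$ is negligible.
\end{lemma}

\begin{proof}
  Fix the field and a number $Q$ with $y_0^{1/C_1}\le Q\le\exp(L^2)$. Applying \eqref{eq:convexity} to products $\chi\overline{\chi'}$ and using duality, we get
  \begin{equation*}
    \sum_{Q(\chi)\le Q}\Big|\sum_{\N\nfr\le x}a_\nfr\chi(\nfr)\Big|^2\ll x\sum_\nfr|a_\nfr|^2\qquad\text{for }x\ge Q^{C_1}.
  \end{equation*}
  There is a set of $O(Q^{C_1\sigma})$ points $y\in[y_0,Q^{C_1}]$ such that the prime sum of each exceptional $\chi$ with $Q(\chi)\le Q$ exceeds $y^{1-\sigma}/2$ in absolute value at one of them. For such a $y$, choose an integer $s$ with $Q^{C_1}\le y^s\le Q^{2C_1}$, and apply the inequality to the $s$-th power of the prime sum. Here $\sum|a_\nfr|^2\le O(sy)^s$, and $s\ll L^2$ is much smaller than $y^\sigma$. So the number of $\chi$ for this $y$ is $\ll O(s)^sy^{2\sigma s}\ll Q^{6C_1\sigma}$.

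  Altogether there are $O(Q^{1/(4M)})$ exceptional $\chi$ with $Q(\chi)\le Q$, and there are none with $Q(\chi)<y_0^{1/C_1}$. Hence the sum of $\N\qfr_\chi^{-1/2}$ over the exceptional $\chi$ is negligible. Now use \eqref{eq:trivial}.
\end{proof}

\begin{lemma}\label{lem:good}
  Let $\chi$ be nontrivial and not exceptional.
  \begin{enumerate}
    \item[(i)] If $\frac12\sqrt L\le\log x\ll L$, then $x^{-1}\sum_{\N\nfr\le x}\chi(\nfr)$ is negligible.
    \item[(ii)] For all $z$, we have $\Re\sum_{\N\pfr\le z}\chi(\pfr)/\N\pfr\le\theta\log L+O(1)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $Q=Q(\chi)$. For $x\ge Q^{C_1}$, (i) follows from \eqref{eq:convexity}. Suppose that $x<Q^{C_1}$. By Rankin's trick, a negligible proportion of the $\nfr$ have no prime factor of norm above $y_0$. Write the others as $\pfr\nfr'$, where $\pfr$ is the last prime factor in a fixed ordering by norm. For each $\nfr'$, the sum over $\pfr$ is $\ll xy_0^{-\sigma}/\N\nfr'$, and (i) follows.

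  In (ii), the primes up to $y_0$ contribute at most $\theta\log L+O(1)$. Those between $y_0$ and $y_1=\max\{y_0,Q^{C_1}\}$ contribute $O(1)$ by partial summation. For $z>y_1$, the remaining ones contribute
  \begin{equation*}
    \int_{1+1/\log z}^{1+1/\log y_1}-\Re\frac{L'}{L}(s,\chi)\dd s+O(1).
  \end{equation*}
  By the Hadamard factorization, the integrand is bounded above by $O(\log Q)$.
\end{proof}

\subsection{An upper bound outside the thin set}

The next estimate is valid however unbalanced the $N_j$ are. It is the only step that requires $t\notin Z$.

\begin{prop}\label{prop:upper}
  We have
  \begin{equation*}
    \sum_{\N\eta_j\le N_j}\ \sum_{\substack{t\bmod\Gamma,\ t\notin Z\\t\text{ belongs to }\eta}}\delta^+(\eta,t)\ll L^{1/4}\prod_jN_j.
  \end{equation*}
\end{prop}

\begin{proof}
  By Lemma~\ref{lem:exceptional}, we may omit the exceptional $\eta$. Write $\eta_j=\dfr_j\cdot(n_j)$, where $\dfr_j$ collects the prime powers in $\eta_j$ whose prime divides another $\eta_i$. Here $n_j$ is a nonzero element of $\Os_S$, taken modulo $M$-th powers of units. The $n_j$ are coprime to each other and to all $\dfr_i$. The series $\sum_\dfr C_0^{\nu(\dfr)}/\prod_j\N\dfr_j$ converges. So we may fix $\dfr$, replace $N_j$ by $N_j/\N\dfr_j$, and assume that $t=\gamma\prod_jn_j^{m_j}$ for a fixed $\gamma$ belonging to $\dfr$.

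  Number $J=\{1,\dots,k\}$ such that $N_1\ge\dots\ge N_k$, and let $z_i=N_i^{1/(\log L)^2}$. We discard $(n_1,\dots,n_k)$ in two cases:
  \begin{enumerate}
    \item[(a)] $\prod_jn_j$ has more than $(\log L)^{3/2}$ prime factors, counted with multiplicity;
    \item[(b)] for some $i$, it has more than $\theta\log L$ distinct prime factors with norm in $(z_i,N_i]$.
  \end{enumerate}
  Relative to $\prod_jN_j$, both contributions are negligible by Rankin's trick. In case (a), we give each prime factor an extra weight $2$. In case (b), we give each prime in the interval an extra weight $A$. The reciprocal norms of these primes have sum $O(\log\log L)$, so we get the bound $L^{O(1)-\theta\log A}(\log L)^{O_A(1)}$, where the first exponent $O(1)$ is independent of the arbitrary constant $A$.

  Call $(n_i,\dots,n_k)$ \emph{admissible} if it extends to a tuple that still occurs in our sum. Let $t_i=\gamma\prod_{l\ge i}n_l^{m_l}$ and $\Lambda_{ij}=\Lambda_j+\sum_{l<i}\ZZ m_l$, and put
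  \begin{equation*}
    W_i(n_i,\dots,n_k)=\prod_{j\ge i}\prod_{\pfr\mid n_j}\big(1+C_0\N\pfr^{-1/2}\big)R_{\Lambda_{ij}}(t_i/c_j;\pfr).
  \end{equation*}
  Our summand is $W_1$, and $W_{k+1}=1$. We claim that, for admissible $(n_{i+1},\dots,n_k)$,
  \begin{equation}\label{eq:step}
    \sum_{n_i:\ (n_i,\dots,n_k)\text{ admissible}}W_i\ll L^{O(\theta)}N_iW_{i+1}.
  \end{equation}
  Applying this $k$ times and taking $\theta$ small enough proves the proposition.

  First consider the primes $\pfr\mid n_j$ with $j>i$. Their norms are at most $N_i$. At most $\theta\log L$ of them have norm above $z_i$. By the inequality in \eqref{eq:average}, we may replace the factors of these primes by the corresponding factors of $W_{i+1}$, at a total cost of $L^{O(\theta)}$. Let $\qfr$ be the product of the other primes. Then $\N\qfr\le N_i^{o(1)}$ because (a) is excluded. Their factors in $W_i$ form a function $F$ of $n_i\in(\Os_S/\qfr)^\times$. By the identity in \eqref{eq:average}, its mean value $\overline F$ is the product of their factors in $W_{i+1}$.

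  Next consider the primes $\pfr\mid n_i$. Since $m_i\in\Lambda_{ii}$, the factor of such a prime is
  \begin{equation*}
    f(\pfr)=\big(1+C_0\N\pfr^{-1/2}\big)R_{\Lambda_{ii}}(t_{i+1}/c_i;\pfr),
  \end{equation*}
  which does not depend on $n_i$. Write $n_i=n'n''$, where $n'$ collects the primes of norm at most $z_i$. Then $\N n'\le N_i^{o(1)}$ and $\prod_{\pfr\mid n''}f(\pfr)\le L^{O(\theta)}$.

  After averaging over units, $F(n'n'')$ depends only on the class of the ideal $(n'')$ in $(\Os_S/\qfr)^\times/\Os_S^\times$, which is a quotient of a ray class group. We apply the Selberg sieve in each class, with remainders estimated by \eqref{eq:convexity}. As $z_i$ and $\N\qfr$ are at most $N_i^{o(1)}$, this gives
  \begin{equation*}
    \sum_{n''}F(n'n'')\ll\frac{\overline F N_i}{\N n'\log(2z_i)}.
  \end{equation*}
  (If $z_i<2$, then $\qfr$ is trivial and no sieve is needed.) Summing over $n'$, we bound the left-hand side of \eqref{eq:step} by
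  \begin{equation}\label{eq:sieved}
    \ll L^{O(\theta)}\frac{N_iW_{i+1}}{\log(2z_i)}\exp\Big(\sum_{\N\pfr\le z_i}\frac{f(\pfr)}{\N\pfr}\Big),
  \end{equation}
  where we omit the primes in $S$ and those dividing some $\dfr_j$ or $n_{i+1}\cdots n_k$.

  Finally, insert \eqref{eq:frobenian}. By admissibility, the characters that appear equal $\chi_{t/c_i,\vartheta}$ for some $t\notin Z$ belonging to a nonexceptional $\eta$. Since $t\notin Z$, each of them ramifies outside $S_0$, so it is nontrivial. Since $\qfr_\chi\mid\prod_j\eta_j$, it is not exceptional. The $O(L)$ omitted primes change the character sums by $O(\log\log L)$. By Lemma~\ref{lem:good}(ii), the exponential in \eqref{eq:sieved} is thus $\ll L^{O(\theta)}\log(2z_i)$, which proves \eqref{eq:step}.
\end{proof}

\section{Estimation of the main contribution}\label{sec:main}

\subsection{The sum over ideals}

By the unit theorem, $\mathscr K=T(K_S)/\RR_{>0}^r\Gamma$ is compact. The map $t\mapsto(t,\log|t|_S)$ identifies $T(K_S)/\Gamma$ with $\mathscr K\times\RR^r$. If $t$ belongs to $\eta$, the product formula gives $\log|t|_S=\sum_jm_j\log\N\eta_j$. Let $\lambda_S=\lambda_K\prod_{\pfr\in S}(1-\N\pfr^{-1})$. By the class number formula, $\mathrm d^\times t$ corresponds to the product of Lebesgue measure and the Haar measure on $\mathscr K$ with
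\begin{equation}\label{eq:volK}
  \vol\mathscr K=[T(\Os_S):\Gamma]\,\lambda_S^r.
\end{equation}

Write $\xi(\eta)=(\log\N\eta_j)_j$. For a character $\chi$ of $\mathscr K$, $f\in C_c^\infty(\RR^{r+1})$ and $u\in\RR^{r+1}$, let
\begin{equation*}
  \Sigma^\pm(\chi,f,u)=\sum_\eta\frac{f(\ell(\xi(\eta))-(0,L)-u)}{\prod_j\N\eta_j}\sum_{\substack{t\bmod\Gamma,\ t\notin Z\\t\text{ belongs to }\eta}}\delta^\pm(\eta,t)\chi(t).
\end{equation*}

\begin{prop}\label{prop:main}
  There are constants $\beta^\pm=1+O(P^{-1/2})$ such that, for fixed $\chi,f$ and uniformly for $|u|\le\sqrt L$,
  \begin{equation*}
    \frac{\Sigma^\pm(\chi,f,u)}{L^{\rho-1}}=\beta^\pm\alpha(X)\lambda_S^\rho\int_{\mathscr K}\chi\int_{\RR^{r+1}}f+o(1).
  \end{equation*}
\end{prop}

\begin{proof}
  Divide the range $\RR_{\ge0}^J$ of $\xi(\eta)$ into unit cubes. The support of $f$ leaves $O(L^{\rho-1})$ of them. Only $O(L^{\rho-3/2})$ of these meet a region $\xi_j\le\sqrt L$. Indeed, either $\xi_j$ is linearly independent of the coordinates of $\ell$, or $\xi_j\gg L$ on the support by Lemma~\ref{lem:alpha}. By Proposition~\ref{prop:upper}, such cubes contribute $O(L^{\rho-5/4})$. From now on, we fix one of the other cubes.

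  We may drop the condition $t\notin Z$. For $t\in Z$, \eqref{eq:thin} shows that $\prod_j\eta_j^{a\cdot m_j}$ is an $l$-th power, and some $a\cdot m_i$ is prime to $l$. The other variables then determine $\eta_i$ up to $l$-th powers. So such $\eta$ have density $O(\exp(-\sqrt L/2))$, and their contribution is negligible by \eqref{eq:trivial} and the Cauchy--Schwarz inequality.

  Now expand \eqref{eq:deltapm} by means of \eqref{eq:characters}. A term is specified by pairwise coprime squarefree ideals $\qfr_j$ and a nontrivial $\chi_\pfr$ for each prime dividing $\qfr=\prod_j\qfr_j$. It occurs if each $\qfr_j$ divides $\eta_j$ and is prime to the other $\eta_i$. For simple $j$, the ideal $\qfr_j$ is trivial. The sum over $t$ vanishes unless $\chi\prod_{\pfr\mid\qfr}\chi_\pfr$ is trivial on $T(\Os_S)$. In that case, for simple $i$, it depends on $\eta_i$ through the Hecke character
  \begin{equation*}
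    \chi^{(i)}:(x)\mapsto\chi(x^{m_i})\prod_{\pfr\mid\qfr}\chi_\pfr(x^{m_i}).
  \end{equation*}
  The corresponding primitive character is of the type considered in Section~\ref{sec:exceptional}.

  Suppose that $\chi$ or $\qfr$ is nontrivial. By the last part of Lemma~\ref{lem:kummer} and weak approximation, we can choose a simple $i$, depending only on the term, for which $\chi^{(i)}$ is nontrivial. The terms where it is exceptional are negligible by Lemma~\ref{lem:exceptional}. In the other terms, fix $\eta'=(\eta_j)_{j\ne i}$. As a function of $\eta_i$, the product of $h^\pm(\eta)$ and the indicator of coprimality to $\qfr$ and $S$ has the form $h^\pm(\eta')\,(1*g)(\eta_i)$. Here $g$ is multiplicative and supported on squarefree ideals. It satisfies $g(\pfr)\ll\N\pfr^{-1/2}$, except that $g(\pfr)\ll1$ if $\pfr$ lies in $S$ or divides a component of $\eta'$. Thus
  \begin{equation*}
    \sum_\dfr|g(\dfr)|\,\N\dfr^{-3/4}\ll C^{\nu(\eta')}.
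  \end{equation*}
  Open the convolution. Use the trivial bound if $\N\dfr>\exp(\sqrt L/2)$, and otherwise use Lemma~\ref{lem:good}(i) with partial summation. The sum over $\eta_i$ is then $C^{\nu(\eta')}$ times a negligible quantity. At most $C^{\nu(\eta')}$ terms occur for each $\eta'$, so their total is negligible by \eqref{eq:trivial}.

  There remains the term with trivial $\chi$ and $\qfr$, where the sum over $t$ gives the factor $[T(\Os_S):\Gamma]$. Write $h^\pm=1*g^\pm$ as a convolution in all variables. From the local factors, we see that
  \begin{equation*}
    \sum_{\dfr=(\dfr_j)}\frac{|g^\pm(\dfr)|}{\prod_j\N\dfr_j}=\prod_{\pfr\notin S}\big(1+O(\N\pfr^{-3/2})\big).
  \end{equation*}
  Hence $\beta^\pm=\sum_\dfr g^\pm(\dfr)/\prod_j\N\dfr_j$ equals $1+O(P^{-1/2})$. By the ideal theorem, the contribution of the cube is
  \begin{equation*}
    [T(\Os_S):\Gamma]\,\beta^\pm\lambda_S^{|J|}\int f(\ell(\xi)-(0,L)-u)\dd\xi+o(1),
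  \end{equation*}
  with the integral taken over the cube. By Lemma~\ref{lem:alpha}, these integrals add up to $(\alpha(X)\int f+o(1))L^{\rho-1}$. Together with \eqref{eq:volK}, this is the claim.
\end{proof}

\subsection{The places in $S$}

\begin{lemma}\label{lem:S}
  Let $\Phi=|\Phi_b|$ with $b\in K^n$. As $B\to\infty$, the upper and lower limits of $\Sigma(\Phi)/L^{\rho-1}$ are both
  \begin{equation*}
    \big(1+O(P^{-1/2})\big)\,\alpha(X)\lambda_S^\rho\int\Phi(t,x)\,\mathrm d^\times t\,\frac{\mathrm dx}x.
  \end{equation*}
\end{lemma}

\begin{proof}
  First let $\Phi\ge0$ be any continuous function of compact support. Its periodization over $\Gamma$ is a function on $\mathscr K\times\RR^{r+1}$. It is a uniform limit of finite sums of products $\chi f$ supported in a fixed compact set. Since $0\le\delta^-\le\delta\le\delta^+$, the claim for such $\Phi$ follows from Proposition~\ref{prop:main}.

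  To treat $|\Phi_b|$, insert into \eqref{eq:Phi} a continuous, compactly supported cutoff $U(K_S)\to[0,1]$ that equals $1$ where $\sum_{v\in S}|e_v|\le E$. This gives a function of the previous kind. The error is at most the sum of the contributions to $\Phi_0$ of the tuples $(e_v)_{v\in S}$ with $s=\sum_v|e_v|>E$.

  By Lemma~\ref{lem:local} and \eqref{eq:sizes}, such a contribution is $O(2^{-s})$ and is supported in a translate of a fixed compact set. Its periodization is therefore $\ll2^{-s}f(\,\cdot-u)$, with a fixed $f$ and $|u|\ll s$. If $|u|\le\sqrt L$, it contributes $O(2^{-s}L^{\rho-1})$ to $\Sigma$ by Proposition~\ref{prop:main}. Otherwise $L\ll s^2$, and the trivial bound gives $O(2^{-s}s^{O(1)})$. The cutoff thus changes both $\Sigma(\Phi)/L^{\rho-1}$ and the integral by $O(2^{-E/2})$. Now let $E\to\infty$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of the Theorem]
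  By Proposition~\ref{prop:reduction}, we only have to verify \eqref{eq:goal}. Integrating over $x$ first, we find
  \begin{equation*}
    \int\Phi_0\,\mathrm d^\times t\,\frac{\mathrm dx}x=\prod_{v\in S}\tau_v\int_0^\infty w(x)\dd x.
  \end{equation*}
  By \eqref{eq:tau}, we have $\alpha(X)\lambda_S^\rho\prod_{v\in S}\tau_v=c_{X,H}(1+O(P^{-1/2}))$. Since $V_0(w,B)$ does not depend on $S$, we may combine \eqref{eq:V} with Lemma~\ref{lem:S} and let $P\to\infty$. This settles the case $b=0$.

  For $b\ne0$, let $S_b$ be a finite set outside which Lemma~\ref{lem:oscillation} holds. Split \eqref{eq:Phi} according to the $e_\pfr$ with $\pfr\in S\setminus S_b$, and use the triangle inequality. The same integration now gives
  \begin{equation*}
    \limsup_{B\to\infty}\frac{|V_b(w,B)|}{BL^{\rho-1}}\le\big(1+O(P^{-1/2})\big)\,c_{X,H}\prod_{\pfr\in S\setminus S_b}\left(1-\frac1{2\N\pfr}\right)\int_0^\infty w(x)\dd x.
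  \end{equation*}
  The right-hand side tends to $0$ as $P\to\infty$.
\end{proof}

\begin{remark*}
  To see the effect of $Z$, take $n=r=1$ in the gluing construction of Section~\ref{sec:setup}. In each chart, with coordinates $(y',t')$, blow up $k+1$ successive points along the parabola $y'^2=t'$, starting at the origin. Each degenerate fibre has two reduced components and $k$ double ones, so $\rho-1=2k+3$. On the last $k-1$ double components, we have $y'^2/t'=1$, hence $\Lambda_j=2\ZZ$ and $c_j=1$.

  Since $G(\Ad)/G(K)$ is compact, the number of points of height $O(B)$ in a fibre is at least the volume of its height ball of radius $B$. Let $t$ run through the squares, and take $\eta_j$ trivial for the four reduced components. Then $2k-2$ variables carry the weight $2$ at each of their primes, and three carry the weight $1$. Subject to the two constraints imposed by $\ell$, the sum of the volumes is $\gg B(\log B)^{4k-3}$. For $k\ge4$, the points above $Z$ therefore outnumber all the others.
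\end{remark*}

\end{document}
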